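\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\dd}{\,\mathrm{d}}

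\title[Exchange tunneling between distant atoms]{Accurate exchange tunneling\\ between distant hydrogen atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ hydrogen atoms with clamped nuclei, the smallest internuclear distance being $R$. We prove that, as $R\to+\infty$, the splitting of the $2^N$ lowest eigenvalues is described by the antiferromagnetic Heisenberg model with coupling constant $1.6365\ldots R^{5/2}e^{-2R}$. For $N=2$, this is the formula predicted by Herring and Flicker in 1964 for the singlet-triplet gap of the hydrogen molecule. The proof also covers core potentials and a pseudo-relativistic kinetic energy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

When the two protons of a hydrogen molecule are held at a large distance $R$, the lowest singlet and triplet energies almost coincide. Their difference, the exchange energy, comes from a tunneling process in which the two electrons swap places. It is the simplest instance of the coupling between spins that underlies magnetism.

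The approximation of Heitler and London \cite{HL} fails for large $R$, where it even gives the wrong sign. Herring \cite{Her} analyzed this failure and argued that distant atoms are nevertheless governed by a Heisenberg Hamiltonian. Gor'kov and Pitaevskii \cite{GP} found the order of magnitude of the coupling by a formal WKB computation. Herring and Flicker \cite{HF} corrected the constant and arrived, in atomic units, at
\begin{equation}\label{eq.HF}
E_{\mathrm{triplet}}-E_{\mathrm{singlet}}\sim\left(4\sqrt\pi\int_0^1q^{\frac32}(2-q)^{\frac12}e^{-q}\dd q\right)R^{\frac52}e^{-2R}\,.
\end{equation}
The constant equals $1.6365\ldots$ Smirnov and Chibisov \cite{SC} extended the computation to alkali atoms. These derivations come without rigorous error bounds, and \eqref{eq.HF} has been disputed. Burrows, Dalgarno and Cohen \cite{BDC} obtained the order $R^3e^{-2R}$. The high precision computations of Si\l kowski and Pachucki \cite{SP} support the power $\frac52$, but leave some doubt about the constant.

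Rigorous formulas of this accuracy are available for one-electron problems and for semiclassical wells. The ion $\mathrm H_2^+$ is treated in \cite{Har,GGHS} and smooth wells in \cite{HS}; see also \cite{GMR,FKSW} for recent one-particle results on singular wells and on distant magnetic wells. For several electrons, the expansion in powers of $R^{-1}$ and the van der Waals law are established in \cite{MS,AS}, and the latter is extended to a pseudo-relativistic model in \cite{BHHV}. The exchange energy is smaller than every term of these expansions. To our knowledge, neither the constant nor the power of $R$ in \eqref{eq.HF} has been proved. The Helffer-Sj\"ostrand formula does not apply here, because the optimal tunneling paths form a continuum and each of them runs through a collision of the two electrons.

In this article, we prove \eqref{eq.HF}, together with the reduction to the Heisenberg model for any finite number of atoms. Our starting point is the work of Duraffour and Raymond \cite{DR} on one-dimensional pseudo-differential double wells. There, an exponential weight shifts the momentum into the complex domain and turns the kinetic energy into a transport operator. The interaction between the wells is then read from a commutator with a cutoff function, so that no Green formula is needed. By following this route, we can also treat a non-local kinetic energy, for which the surface integrals of \cite{Her,GP,HF} are not available.

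\subsection{Framework, heuristics and main result}

Let $N\geq2$ and fix $X_1^0,\dots,X_N^0\in\R^3$ with $\min_{j\neq l}|X_j^0-X_l^0|=1$. The nuclei are located at $X_j=RX_j^0$. We call $j$ and $l$ neighbours, and write $j\sim l$, when $|X_j-X_l|=R$. With $D=-i\nabla$, the Hamiltonian is
\[
H_R=\sum_{j}a(D_{x_j})-\sum_{j,l}V(x_j-X_l)+\sum_{j<l}\left(\frac1{|x_j-x_l|}+\frac1{|X_j-X_l|}\right).
\]

\begin{assumption}\label{hyp}
The function $V\geq0$ is radial and $V(x)=|x|^{-1}$ for $|x|\geq r_0$. Moreover, one of the following holds.
\begin{enumerate}
\item[\rm(S)] $a(\xi)=\frac12|\xi|^2$, and $r\mapsto rV(r)$ is smooth on $[0,+\infty)$.
\item[\rm(P)] $a(\xi)=\sqrt{c^2|\xi|^2+c^4}-c^2$ with $c\geq2$, and $V$ is smooth on $\R^3$ with $V(x)\leq|x|^{-1}$.
\end{enumerate}
\end{assumption}

Hydrogen is case (S) with $V=|x|^{-1}$. Other choices of $V$ model one valence electron outside a frozen core. Case (P) describes pseudo-relativistic electrons and nuclei of finite size. We define $H_R$ through its quadratic form. It acts on $L^2(\R^{3N})$ and on the space $\mathcal H=\bigwedge^NL^2(\R^3;\mathbb C^2)$ of $N$ electrons with spin. We write $\lambda_n(H_R)$ for its min-max values \emph{on $\mathcal H$}.

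The atomic operator $\fh=a(D)-V$ has essential spectrum $[0,+\infty)$ and a simple lowest eigenvalue $E_0<0$, with a positive, radial, normalized eigenfunction $\varphi$ (see \cite{Sim,CMS}). In case (P), Kato's inequality $|x|^{-1}\leq\frac\pi2|D|$ gives $E_0>-c^2$. Viewing $a$ as a function of one variable, we can thus define $\kappa>0$ (with $\kappa<c$ in case (P)), $v$ and $\nu$ by
\[
a(i\kappa)=E_0\,,\qquad v=-\frac{\mathrm d}{\mathrm d\kappa}a(i\kappa)>0\,,\qquad\nu=\frac1v\,.
\]
Proposition \ref{prop.decay} shows that $\varphi(x)\sim A|x|^{\nu-1}e^{-\kappa|x|}$ at infinity, with $A>0$. For hydrogen, $\kappa=v=\nu=1$ and $A=\pi^{-1/2}$.

Here is how to guess the size of the coupling. In imaginary time, an electron travels to a neighbouring nucleus at speed $v$, with an amplitude of order $R^{2\nu-1}e^{-\kappa R}$. Two electrons that swap places may cross anywhere between the nuclei, which gives a factor $R$. They cross at a transverse distance $\rho\approx\sqrt R$, so that their repulsion contributes
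\[
\exp\left(-\int_{|t|\lesssim R}\frac{\mathrm dt}{\sqrt{\rho^2+4v^2t^2}}\right)\approx R^{-\frac\nu2}\,.
\]
This leads us to set $\Delta(R)=\mathsf C\,R^{\frac{7\nu}2-1}e^{-2\kappa R}$. The right constant turns out to be
\[
\mathsf C=\frac{2^{4-\nu}\pi^2A^4v}{\kappa^{2+\frac\nu2}}\,\Gamma\Big(1+\frac\nu2\Big)\int_0^1q^{\frac{3\nu}2}(2-q)^{\frac\nu2}e^{-\nu q}\dd q\,.
\]
With $\mathbf S_j$ the spin $\frac12$ operators on $(\mathbb C^2)^{\otimes N}$, the Heisenberg Hamiltonian is
\[
H_{\mathrm{spin}}=\sum_{j<l,\ j\sim l}\mathbf S_j\cdot\mathbf S_l\,.
\]
We write $\tO(f)$ for a quantity that is $\cO((\log R)^Mf)$ for some $M$. Our result is the following.

\begin{theorem}\label{thm.main}
Under Assumption \ref{hyp}, there is a real number $E(R)=NE_0+\cO(R^{-2})$ such that, as $R\to+\infty$,
\[
\lambda_n(H_R)=E(R)+\Delta(R)\left(\lambda_n(H_{\mathrm{spin}})+\tO(R^{-\frac12})\right),\qquad1\leq n\leq2^N\,.
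\]
Moreover, $\liminf_{R\to+\infty}\big(\lambda_{2^N+1}(H_R)-\lambda_{2^N}(H_R)\big)>0$.
\end{theorem}

For $N=2$, the eigenvalues of $H_{\mathrm{spin}}$ are $-\frac34$ (singlet) and $\frac14$ (triplet). The reduction in Section \ref{sec.inter} commutes with the total spin, and we obtain:

\begin{corollary}[Herring-Flicker formula]
For the hydrogen molecule, \eqref{eq.HF} holds, and the difference of the two sides is $\tO(R^2e^{-2R})$.
\end{corollary}

\begin{remark}
The remainder announced in \cite{HF} is $\cO(R^2e^{-2R})$, so we lose a power of $\log R$. In case (S), where $\nu=1/\kappa$, the expression $\Delta(R)$ is the one predicted in \cite{SC}. We have not seen it stated in case (P). Our estimates are not uniform in $N$.
\end{remark}

\subsection{Organization and strategy}

In Section \ref{sec.atom}, we conjugate the atomic operator by its ground state. As in \cite{DR}, the outcome is a transport operator to leading order. It also generates a Markov process, which we show to follow straight rays (Lemma \ref{lem.rays}). Such processes were brought to tunneling problems in \cite{JMS}, and path integrals were applied to $N$-body decay in \cite{CS}.

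In Section \ref{sec.sealed}, we seal, for each electron, all the nuclei except its own. The ground state $\psi$ of the sealed operator plays the role of Herring's localized functions. Using positivity in place of weighted $L^2$ estimates, we bound $\psi$ pointwise with an explicit polynomial loss (Proposition \ref{prop.sealed}).

In Section \ref{sec.wkb}, we justify the WKB amplitude of \cite{GP,HF,SC} in the region where two electrons cross (Proposition \ref{prop.wkb}). The approximation breaks down when the electrons collide or meet near a nucleus. Corollary \ref{cor.L2} shows that these configurations carry little weight.

Theorem \ref{thm.main} is proved in Section \ref{sec.inter}. The function $\psi$ solves the unsealed equation up to an error whose square has the same exponential size as the splitting. The reduction to an interaction matrix succeeds because this square is smaller by a power of $R$ (Lemma \ref{lem.seal}). We then compute the matrix with the commutator method of \cite{DR}. Appendix \ref{sec.A} deals with the decay of $\varphi$.

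Throughout, $R$ is large, the constants $C$ do not depend on $R$, and
\[
\Lambda=(\log R)^2\,,\qquad\langle y\rangle=(1+|y|^2)^{\frac12}\,,\qquad\hat y=y/|y|\,.
\]
Note that $e^{-\delta\Lambda}=\cO(R^{-\infty})$ for all $\delta>0$. Pointwise estimates on $\psi$ are meant almost everywhere.

\section{The atom and its conjugated operator}\label{sec.atom}

The following proposition is proved in Appendix \ref{sec.A}.

\begin{proposition}\label{prop.decay}
The function $\log\varphi$ is Lipschitz on $\R^3$. There is $A>0$ such that, for every $n\geq0$, as $r\to+\infty$,
\[
\varphi^{(n)}(r)=(-\kappa)^nA\,r^{\nu-1}e^{-\kappa r}\left(1+\cO(r^{-1})\right).
\]
\end{proposition}

\subsection{Conjugation by the ground state}

In case (P), we have (see \cite[Theorem 7.12]{LL})
\[
a(\xi)=\int_{\R^3}(1-\cos\xi\cdot z)J(z)\dd z\,,\qquad J(z)=\frac{c^3K_2(c|z|)}{2\pi^2|z|^2}>0\,,
\]
where $K_2$ is the modified Bessel function. The function $|z|^2e^{\kappa'|z|}J(z)$ is integrable for all $\kappa'<c$. The formula therefore extends holomorphically to $|\mathrm{Im}\,\xi|<c$. Differentiating it at $\xi=i\kappa\omega$, with $|\omega|=1$, gives
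\begin{equation}\label{eq.v}
\int_{\R^3}z\,(e^{-\kappa\omega\cdot z}-1)J(z)\dd z=-v\omega\,.
\end{equation}
In both cases, we set $\sG=-\varphi^{-1}(\fh-E_0)\varphi$.

\begin{lemma}\label{lem.conj}
There exist $\delta_0\in(0,\kappa)$, $C>0$ and a vector field $\beta(y)=-v\hat y+\cO(\langle y\rangle^{-1})$ such that $\sG y=\beta$ and, for all smooth real $f$ with $|\nabla f|\leq\delta_0$,
\[
\left|e^{-f}\sG e^f-\beta\cdot\nabla f\right|(y)\leq C\sup_{z\in\R^3}e^{-\delta_0|z|}\left(|\nabla f|^2+|\nabla^2f|\right)(y+z)\,.
\]
\end{lemma}

\begin{proof}
Proposition \ref{prop.decay} gives $\nabla\log\varphi=-\kappa\hat y+\cO(\langle y\rangle^{-1})$. In case (S), we have $v=\kappa$ and $\sG=\frac12\nabla\cdot\nabla+\nabla\log\varphi\cdot\nabla$, so the claim is immediate.

In case (P), set $\varrho(y,z)=\varphi(y+z)/\varphi(y)$. Then
\[
\sG u(y)=\beta(y)\cdot\nabla u(y)+\int\big(u(y+z)-u(y)-z\cdot\nabla u(y)\big)\varrho(y,z)J(z)\dd z\,,
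\]
with $\beta(y)=\int z(\varrho(y,z)-1)J(z)\dd z$. Fix $\kappa'\in(\kappa,c)$. We have $\varrho\leq C\langle z\rangle^{|\nu-1|}e^{\kappa|z|}$. Treating $|z|\leq|y|/2$ and $|z|>|y|/2$ separately, we also find $|\log\varrho+\kappa\hat y\cdot z|\leq C|z|\langle z\rangle/\langle y\rangle$. Hence
\[
|\varrho(y,z)-e^{-\kappa\hat y\cdot z}|\leq C|z|e^{\kappa'|z|}\langle y\rangle^{-1}\,,
\]
and \eqref{eq.v} gives the expansion of $\beta$. The last assertion follows from Taylor's formula for $u=e^f$, provided that $\kappa'+2\delta_0<c$.
\end{proof}

\subsection{Concentration along rays}

Let $B$ be the L\'evy process with generator $-a(D)$, started at $y$. Weighting its law by
\[
\frac{\varphi(B_t)}{\varphi(y)}\exp\int_0^t\big(V(B_s)+E_0\big)\dd s
\]
defines a Markov process $Y$, with law $\Prob_y$. By the Feynman-Kac formula \cite{Sim,CMS}, its semigroup is $\varphi^{-1}e^{-t(\fh-E_0)}\varphi$. If $u(t,y)$ and its derivatives of order at most two are $\cO(e^{\delta_0|y|})$, then
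\[
u(t,Y_t)-\int_0^t(\partial_s+\sG)u(s,Y_s)\dd s
\]
is a martingale. In case (S), this holds because $Y$ is a Brownian motion with the bounded drift $\beta$. In case (P), it is It\^o's formula for $\varphi u$. In particular, $Y_t-\int_0^t\beta(Y_s)\dd s$ is a martingale and $\E_y|Y_t-y|^2\leq C(1+t^2)$.

The ray issued from $y$ is $\gamma_y(t)=(|y|-vt)_+\,\hat y$.

\begin{lemma}\label{lem.rays}
There exist $C,\delta>0$ such that, for all $y\in\R^3$ and $t_0\geq1$,
\[
\Prob_y\Big(\sup_{t\leq t_0}|Y_t-\gamma_y(t)|>6\Lambda\sqrt{t_0}\Big)\leq Ct_0e^{-\delta\Lambda}\,.
\]
\end{lemma}

\begin{proof}
Set $\gamma=\gamma_y$, $d=\Lambda\sqrt{t_0}$ and $t_1=\min(t_0,(|y|-2d)_+/v)$. If $t<t_1$ and $|x-\gamma(t)|<d$, then $|x|>d$, so that
\[
(x-\gamma)\cdot(\beta(x)-\dot\gamma)\leq-v(x-\gamma)\cdot(\hat x-\hat\gamma)+C\leq C\,.
\]
Let $\delta\leq\delta_0$ and $f(t,x)=\delta\langle(x-\gamma(t))/\sqrt{t_0}\rangle$. At such points, Lemma \ref{lem.conj} yields $(\partial_t+\sG)e^f\leq Ct_0^{-1}e^f$. By optional stopping, $|Y_t-\gamma(t)|<d$ on $[0,t_1]$, except with probability $Ce^{-\delta\Lambda}$.

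If $t_1<t_0$, we then have $|Y_{t_1}|\leq3d$, and $|\gamma|\leq2d$ on $[t_1,t_0]$. Lemma \ref{lem.conj} also gives
\[
e^{-\delta\langle x\rangle}\sG e^{\delta\langle x\rangle}\leq-\delta v+C\delta^2+C\langle x\rangle^{-1}\,,
\]
so $\sG e^{\delta\langle x\rangle}$ is bounded from above when $\delta$ is small. By the Markov property and optional stopping, $|Y|$ exceeds $4d$ on $[t_1,t_0]$ with probability at most $C(e^{3\delta d}+t_0)e^{-4\delta d}$.
\end{proof}

\section{The sealed operator and first spectral estimates}\label{sec.sealed}

Fix $\eta\in(0,|E_0|]$ such that $\fh\geq E_0+\eta(1-|\varphi\rangle\langle\varphi|)$. Let $L\geq\max(1,r_0,2N^2/\eta)$ be a constant, to be fixed in Lemma \ref{lem.weight}. We split $V=k+V_L$, with $k=V\one_{|x|\leq L}$, and define on $L^2(\R^{3N})$ the sealed operator
\[
H_R^{\mathrm s}=H_R+K\,,\qquad K=\sum_{j\neq l}k(x_j-X_l)\,.
\]
In the variables $y_j=x_j-X_j$, it reads $H_R^{\mathrm s}=H_0+W$. Here $H_0=\sum_j\fh_j$ has the ground state $\varphi_0(y)=\prod_j\varphi(y_j)$, and $W=\sum_{j<l}W_{jl}$ with
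\[
W_{jl}=\frac1{|x_j-x_l|}+\frac1{|X_j-X_l|}-V_L(x_j-X_l)-V_L(x_l-X_j)\,.
\]
The attraction exerted on electron $j$ by the other nuclei is $w_j(y_j)=\sum_{l\neq j}V_L(x_j-X_l)$. This section contains the proofs of the next three statements.

\begin{proposition}[Spectral gap]\label{prop.gap}
There is $\eta_1>0$ such that $\lambda_{2^N+1}(H_R)\geq NE_0+\eta_1$.
\end{proposition}

\begin{lemma}[A slowly varying weight]\label{lem.weight}
If $L$ is large enough, there is a smooth radial function $F\geq1$ on $\R^3$ such that
\begin{equation}\label{eq.F}
F(y)\leq R^Ce^{C|y|/R}\ \text{ on }\R^3\,,\qquad F(y)=\tO\big(R^\nu\langle R-|y|\rangle^{-\nu}\big)\ \text{ for }|y|\leq R+\Lambda\,,
\end{equation}
and, for $p\in\{1,2\}$ and all $j$,
\begin{equation}\label{eq.super}
F^{-p}\sG F^p+p\,w_j\leq\frac{4N+1}R\left(1-N\one_{|y|\geq2L}\right).
\end{equation}
\end{lemma}

\begin{proposition}[Pointwise Agmon estimate]\label{prop.sealed}
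The bottom of the spectrum of $H_R^{\mathrm s}$ is a simple eigenvalue $\mu=NE_0+\cO(R^{-2})$. Its normalized eigenfunction $\psi\geq0$ satisfies $\|\psi-\varphi_0\|=\cO(R^{-2})$ and
\begin{equation}\label{eq.agmon}
\psi(y)\leq C\prod_j\varphi(y_j)F(y_j)\,.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop.gap}}

Take a partition $\sum_{l=0}^N\alpha_l^2=1$ on $\R^3$ with $|\nabla\alpha_l|\leq C/R$, where, for $l\geq1$, $\alpha_l$ equals $1$ on $B(X_l,R/4)$ and is supported in $B(X_l,R/3)$. The localization error for $a(D)$ is $\cO(R^{-2})$ in norm. This is the IMS formula in case (S). In case (P), it follows from Schur's test for the kernel $\frac12\sum_l(\alpha_l(x)-\alpha_l(x'))^2J(x-x')$. If $\Pi$ is the orthogonal projection on the span of the $N$ functions $\varphi_l=\alpha_l\varphi(\cdot-X_l)$, $l\geq1$, we get
\[
a(D)-\sum_lV(\cdot-X_l)\geq E_0+\eta(1-\Pi)-CR^{-1}\,.
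\]
Set $\mathbf\Pi=\Pi^{\otimes N}$ and $U=t\sum_{j<l}\min(1,|x_j-x_l|^{-1})$, with $t\in(0,1]$ so small that $U\leq\eta/2$. Since $U\geq\frac12\mathbf\Pi U\mathbf\Pi-(1-\mathbf\Pi)U(1-\mathbf\Pi)$, we find
\[
H_R\geq NE_0+\tfrac\eta2(1-\mathbf\Pi)+\tfrac12\mathbf\Pi U\mathbf\Pi-CR^{-1}\,.
\]
The products $\varphi_{l_1}\otimes\dots\otimes\varphi_{l_N}$ have disjoint supports, so they diagonalize $\mathbf\Pi U\mathbf\Pi$. When two indices coincide, the eigenvalue is bounded below by a positive constant. Thus $H_R\geq NE_0+2\eta_1(1-\mathbf\Pi')-CR^{-1}$ for some $\eta_1>0$, where $\mathbf\Pi'$ projects on the $N!$ products with distinct indices. These span the regular representation of the symmetric group. Hence $\mathbf\Pi'$ has rank $2^N$ on $\mathcal H$, and the min-max principle concludes. \qed

\subsection{Proof of Lemma \ref{lem.weight}}

Let $R'$ run over the distinct values of $|X_j-X_l|$, $j\neq l$, and set $d_{R'}(r)=((R'-r)^2+L^2)^{1/2}$. Every point is at distance less than $R/2$ from at most one nucleus. Moreover, $\max(L,|R'-r|)^{-1}\leq d_{R'}^{-1}+Ld_{R'}^{-2}$. Therefore, with $r=|y|$,
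\[
w_j(y)\leq\frac{2N}R+\sum_{R'}\left(d_{R'}^{-1}+Ld_{R'}^{-2}\right),\qquad\text{and}\qquad w_j(y)\leq\frac{2N}R\quad\text{if }r\leq2L\,.
\]
Take a smooth $\vartheta:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,+\infty)$. We set $F(y)=e^{f(|y|)}$, where $f(0)=0$ and
\[
f'(r)=\nu\,\vartheta\Big(\frac rL\Big)\left(\frac{N(4N+1)}R+\sum_{R'}\left(d_{R'}^{-1}+2Ld_{R'}^{-2}\right)\right).
\]
Integration gives \eqref{eq.F}. Indeed, for $r\leq R+\Lambda$, only the term $d_R^{-1}$ has an unbounded integral.

With $C$ independent of $L$, and for $R$ large depending on $L$, we have $0\leq f'\leq C/L$ everywhere and $f'\leq C/R$ on $[0,R/2]$. It follows that
\[
\langle y\rangle^{-1}|\nabla f|+|\nabla f|^2+|\nabla^2f|\leq C\Big(\frac1{LR}+\sum_{R'}d_{R'}^{-2}\Big).
\]
Since $d_{R'}(|y|)\leq(1+|z|)\,d_{R'}(|y+z|)$, Lemma \ref{lem.conj} gives, for $L$ large,
\[
F^{-p}\sG F^p\leq-p\,vf'+C\Big(\frac1{LR}+\sum_{R'}d_{R'}^{-2}\Big).
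\]
As $v\nu=1$, this implies \eqref{eq.super} as soon as $L\geq2C$. \qed

\subsection{Proof of Proposition \ref{prop.sealed}}

We have $W\geq-N^2/L\geq-\eta/2$, so the second min-max value of $H_R^{\mathrm s}$ is at least $NE_0+\eta/2$. When all $|y_j|\leq R/4$, we have $|W|\leq C|y|R^{-2}$, and hence $\|W\varphi_0\|=\cO(R^{-2})$. The spectral theorem gives the estimates on $\mu$ and $\psi-\varphi_0$.

The semigroup of $H_R^{\mathrm s}$ preserves positivity, so that $\psi\geq0$ and $\psi\leq Ce^{-H_0}\psi$. The operator $e^{-H_0}$ maps $L^2$ to $L^\infty$ (see \cite{Sim} in case (S); in case (P), $V$ is bounded and $e^{-a}\in L^2$). Thus $\psi\leq C$.

Let $\mathcal B=\{\max_j|y_j|<2L\}$ and $M=H_R^{\mathrm s}-\mu+\one_{\mathcal B}$. Since $\mu$ is simple and isolated and $\one_{\mathcal B}\psi\neq0$, the spectrum of $M$ has a positive lower bound. Hence $M^{-1}=\int_0^\infty e^{-tM}\dd t$ preserves positivity. The function $\Psi=\prod_j(\varphi F)(y_j)$ belongs to $H^2$. Using \eqref{eq.super} and $W+NE_0-\mu\geq-\sum_jw_j$, we get
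\[
M\Psi\geq(1-CR^{-1})\one_{\mathcal B}\Psi\geq C^{-1}\one_{\mathcal B}\psi=C^{-1}M\psi\,.
\]
Applying $M^{-1}$ gives \eqref{eq.agmon}. \qed

\section{WKB approximation between two neighbouring atoms}\label{sec.wkb}

\subsection{Coordinates and statement}

We fix two neighbours, labelled $1$ and $2$, and write $X_2-X_1=R\omega$. From now on, we reverse the sign of the second variable: $y_2=X_2-x_2$. This is harmless since $a$, $\varphi$ and $F$ are even. The exchange of $x_1$ and $x_2$ becomes
\[
P:(y_1,y_2)\mapsto(R\omega-y_2,R\omega-y_1)\,.
\]
For $j=1,2$, we write $y_j=s_j\omega+y_j^\perp$ with $y_j^\perp\perp\omega$, and we let $y^\perp=(y_1^\perp,y_2^\perp)$. We use the variables
\[
\zeta=R-s_1-s_2\,,\qquad\rho=|y_1^\perp+y_2^\perp|\,,\qquad\sigma=\tfrac12(R+s_1-s_2)\,.
\]
Thus $\zeta$ and $\rho$ are the longitudinal and transverse separations of the two electrons, and $\sigma$ is the abscissa of their midpoint. We also set
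\[
\sigma_1=\sigma\,,\qquad\sigma_2=R-\sigma\,,\qquad m=\min(\sigma_1,\sigma_2)\,,\qquad\tau=\frac{m(R-m)}R\,,
\]
so that $s_j=\sigma_j-\zeta/2$ and $\mathrm ds_1\mathrm ds_2=\mathrm d\sigma\mathrm d\zeta$. The crossing region is $\cT=\{\fd+|\zeta|\leq\Lambda\}$, where
\[
\fd=\fd_1+\fd_2+\sum_{l\geq3}|y_l|\,,\qquad\fd_j=|y_j|+|R\omega-y_j|-R\,.
\]
The map $P$ changes the sign of $\zeta$ and preserves $\sigma$, $\rho$, $|y^\perp|$ and $\fd$. Since $\fd_j$ is the sum of the non-negative numbers $|y_j|-s_j$ and $|R\omega-y_j|-(R-s_j)$, we have on $\cT$, for $j=1,2$,
\begin{equation}\label{eq.tube}
\big||y_j|-\sigma_j\big|\leq\Lambda\,,\qquad\big||R\omega-y_j|-(R-\sigma_j)\big|\leq\Lambda\,,\qquad|y_j^\perp|^2\leq2\Lambda(m+\Lambda)\,.
\end{equation}
We multiply $\psi$ by an exponential weight whose phase is odd under $P$:
\[
g=e^{\kappa R+\Phi}\psi\,,\qquad\Phi=\frac\kappa2\sum_{j=1}^2\big(|y_j|-|R\omega-y_j|\big)\,.
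\]
Note that
\begin{equation}\label{eq.Phi}
\kappa R+\Phi-\kappa|y_1|-\kappa|y_2|=-\tfrac\kappa2(\fd_1+\fd_2)\,.
\end{equation}
For $m>0$, the WKB amplitude and the corresponding approximation of $g$ are
\[
\chi_0=\left(\frac R{R-m}\sqrt{\frac\rho m}\;e^{-\frac mR}\right)^{\nu},\qquad G_0=A^2(R\tau)^{\nu-1}\chi_0\,e^{-\frac{\kappa|y^\perp|^2}{4\tau}}\prod_{l\geq3}\varphi(y_l)\,.
\]

\begin{proposition}[WKB approximation]\label{prop.wkb}
We have
\begin{enumerate}[\rm(i)]
\item $g\leq R^Ce^{-\kappa\fd/3}$ on $\R^{3N}$;
\item $g=\tO\big(R^{\frac{3\nu}2-1}\langle m\rangle^{-1}\langle\rho\rangle^{\frac\nu2}\big)$ on $\cT$;
\item $g=G_0\big(1+\cO(\Lambda^2/\rho)\big)$ on $\cT\cap\{\rho\geq\Lambda^4\}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop.wkb}}

Point (i) follows from \eqref{eq.agmon}, \eqref{eq.F} and \eqref{eq.Phi}, since $|y_j|\leq R+\fd$ for all $j$. We now take $y\in\cT$.

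\subsubsection{A representation of the amplitude}

Let $\chi=\psi/\varphi_0$. Let $\mathbf Y=(Y_1,\dots,Y_N)$ consist of independent copies of the process $Y$ started at $y_1,\dots,y_N$, and let $\gamma=(\gamma_1,\dots,\gamma_N)$ be the corresponding rays. Set $T=C_0R$, where $\eta C_0\geq3\kappa$ and $vC_0\geq2$. The Feynman-Kac formula, extended from bounded potentials to $W$ by monotone convergence, gives
\[
\chi(y)=e^{(\mu-NE_0)T}\,\E_y[Z]\,,\qquad Z=e^{-\int_0^TW(\mathbf Y(t))\dd t}\chi(\mathbf Y(T))\,.
\]
The prefactor is $1+\cO(R^{-1})$. Consider the event
\[
\Omega=\big\{|Y_j(t)-\gamma_j(t)|\leq6\Lambda\sqrt{1+t}\ \text{ for all }j\text{ and all }t\leq T\big\}\,.
\]
Lemma \ref{lem.rays}, applied to the integers $t_0\leq T+1$, shows that $\Prob_y(\Omega^c)=\cO(R^{-\infty})$. By \eqref{eq.agmon},
\[
Z\leq C\,Z_1\exp\Big(-\int_0^T\frac{\mathrm dt}{|R\omega-Y_1-Y_2|}\Big)\,,\qquad Z_1=\prod_je^{\int_0^Tw_j(Y_j)\dd t}F(Y_j(T))\,.
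\]
By \eqref{eq.super}, the process $\exp\big(\int_0^t(pw_j(Y_j)-\frac{4N+1}R)\dd s\big)F(Y_j(t))^p$ is a supermartingale. Hence $\E_y[Z_1^p]\leq C\prod_jF(y_j)^p$ for $p=1,2$, and the Cauchy-Schwarz inequality yields
\begin{equation}\label{eq.FK}
\chi(y)=(1+\cO(R^{-1}))\,\E_y[Z\one_\Omega]+\cO(R^{-\infty})\,.
\end{equation}
Finally, $\varphi_0\geq e^{-2\kappa R}$ on $\cT$. The spectral gap of $H_0$ and the $L^2\to L^\infty$ bound on $e^{-H_0}$ then give
\begin{equation}\label{eq.end}
\begin{split}
\E_y|\chi(\mathbf Y(T))-1|&=\varphi_0(y)^{-1}\big(e^{-T(H_0-NE_0)}|\psi-\varphi_0|\big)(y)\\
&\leq(1+Ce^{2\kappa R-\eta T})\|\psi-\varphi_0\|=\cO(R^{-2})\,.
\end{split}
\end{equation}

\subsubsection{The upper bound}

Let $b=\rho+\Lambda^2$. On $\Omega$, we have $|R\omega-Y_1-Y_2|\leq b+2vt+12\Lambda\sqrt t$, so that
\[
\int_0^T\frac{\mathrm dt}{|R\omega-Y_1-Y_2|}\geq\int_0^T\left(\frac1{b+2vt}-\frac{12\Lambda\sqrt t}{(b+2vt)^2}\right)\mathrm dt\geq\frac\nu2\log\frac Rb-C\,.
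\]
With \eqref{eq.FK}, \eqref{eq.F} and \eqref{eq.tube}, we deduce that
\[
\chi(y)\leq C(b/R)^{\frac\nu2}\prod_jF(y_j)=\tO\big(R^{\frac\nu2}\langle m\rangle^{-\nu}\langle\rho\rangle^{\frac\nu2}\big)\,.
\]
By \eqref{eq.Phi} and Proposition \ref{prop.decay}, $e^{\kappa R+\Phi}\varphi_0=\tO((R\langle m\rangle)^{\nu-1})$ on $\cT$. This proves (ii).

\subsubsection{Reduction to the transport equation}

We now assume that $\rho\geq\Lambda^4$. By \eqref{eq.tube},
\begin{equation}\label{eq.mrho}
m\geq\rho\,,\qquad m^{-\frac12}\leq C\Lambda^{\frac12}\rho^{-1}\,.
\end{equation}

First, we discard the other atoms. Let $l\geq3$ and $j<l$. The nucleus $X_l$ is at distance at least $R/2$ from the segment $[X_1,X_2]$. On $\Omega$, electrons $1$ and $2$ stay within $C\Lambda\sqrt R$ of this segment, and the others stay within $C\Lambda\sqrt R$ of their nuclei. Since $W_{jl}$ vanishes there when $y_l=0$, we get $|W_{jl}(\mathbf Y)|\leq C\Lambda R^{-3/2}$. Its integral over $[0,T]$ is $\cO(\Lambda R^{-1/2})=\cO(\Lambda^2/\rho)$.

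Next, we study $W_{12}$ near the rays. For $j=1,2$ and $t\leq T$,
\begin{align*}
|R\omega-\gamma_j(t)|&\geq\min(R,\,m-\Lambda+vt)\,,\\
|R\omega-\gamma_1(t)-\gamma_2(t)|&\geq\max\big(\rho-2vt,\ \min(vt,R-\Lambda)-\Lambda\big)\,.
\end{align*}
These distances are all at least $(\rho+t)/C$. Therefore, at distance $o(\rho+t)$ from $\gamma(t)$,
\begin{equation}\label{eq.dW}
|\nabla^nW_{12}|\leq C(\rho+t)^{-n-1}\,,\qquad n=1,2\,.
\end{equation}
Set $\Xi_t=(Y_1-\gamma_1,Y_2-\gamma_2)(t)$. On $\Omega$, we have $|\Xi_t|\leq C\Lambda\sqrt{1+t}\leq C(\rho+t)/\Lambda$, and Taylor's formula gives
\[
\int_0^T\big(W_{12}(\mathbf Y)-W_{12}(\gamma)\big)\dd t=S+\cO\Big(\frac{\Lambda^2}\rho\Big)\,,\qquad S=\int_0^T\nabla W_{12}(\gamma)\cdot\Xi_t\dd t=\cO\Big(\frac\Lambda{\sqrt\rho}\Big)\,.
\]
The random variable $S$ is almost centered. Indeed,
\[
\E_y[Y_j(t)-\gamma_j(t)]=\E_y\int_0^t(\beta(Y_j)-\dot\gamma_j)\dd s\,.
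\]
For $s\leq m/(4v)$, we have $|\gamma_j(s)|\geq m/2$, so the integrand is $\cO(\Lambda\sqrt{1+s}/m)$ on $\Omega$. The contributions of $\Omega^c$ to both sides are $\cO(R^{-\infty})$, because $\beta$ is bounded and $\E_y|\Xi_t|^2\leq CR^2$. For $t\geq m/(4v)$, we simply use the definition of $\Omega$. Altogether,
\[
|\E_y[\Xi_t\one_\Omega]|\leq C\Lambda\sqrt{1+t}\,\min\Big(1,\frac{1+t}m\Big)\,,
\]
and \eqref{eq.dW} gives $\E_y[S\one_\Omega]=\cO(\Lambda m^{-1/2})$. We insert $e^{-S}=1-S+\cO(\Lambda^2/\rho)$ in the definition of $Z$. With \eqref{eq.end} and \eqref{eq.mrho}, we obtain
\begin{equation}\label{eq.transport}
\E_y[Z\one_\Omega]=\big(1+\cO(\Lambda^2/\rho)\big)\exp\Big(-\int_0^TW_{12}(\gamma(t))\dd t\Big)\,.
\end{equation}

\subsubsection{Integration along the rays}

For $j=1,2$, we replace $\gamma_j(t)=y_j-\min(vt,|y_j|)\hat y_j$ by
\[
\tilde\gamma_j(t)=(\sigma_j-vt)_+\,\omega+y_j^\perp\,.
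\]
Since $|\hat y_j-\omega|^2\leq2\Lambda/|y_j|$, we have $|\gamma_j-\tilde\gamma_j|\leq C\Lambda(1+t/\sqrt m)=o(\rho+t)$. By \eqref{eq.dW} and \eqref{eq.mrho}, the integral in \eqref{eq.transport} changes by $\cO(\Lambda^2/\rho)$.

In $W_{12}(\tilde\gamma)$, we then drop $y_j^\perp$ from the two attractive terms. For $vt\geq m$, we also drop $\rho$ from the repulsive term. By \eqref{eq.tube}, the cost is at most $C\int_0^\infty\Lambda m(m+t)^{-3}\dd t=\cO(\Lambda/m)$. For $vt\geq m$, one electron has reached its nucleus and the four remaining terms cancel exactly. Hence, up to $\cO(\Lambda^2/\rho)$,
\begin{align*}
-v\int_0^TW_{12}(\gamma)\dd t&=\int_0^m\left(\frac1{m+s}+\frac1{R-m+s}-\frac1{\sqrt{\rho^2+4s^2}}-\frac1R\right)\mathrm ds\\
&=\log\frac{2R}{R-m}-\frac12\log\frac{4m}\rho-\frac mR+\cO\Big(\frac{\rho^2}{m^2}\Big)\,.
\end{align*}
The last line is $v\log\chi_0+\cO(\Lambda/m)$. Since $\chi_0\geq R^{-C}$, we deduce from \eqref{eq.FK} and \eqref{eq.transport} that $\chi=\chi_0(1+\cO(\Lambda^2/\rho))$.

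Finally, \eqref{eq.tube} gives $|y_1||y_2|=R\tau(1+\cO(\Lambda/m))$ and
\[
\fd_j=\frac{|y_j^\perp|^2}{|y_j|+s_j}+\frac{|y_j^\perp|^2}{|R\omega-y_j|+R-s_j}=\frac{|y_j^\perp|^2}{2\tau}+\cO\Big(\frac{\Lambda^2}m\Big)\,.
\]
Point (iii) now follows from \eqref{eq.Phi} and Proposition \ref{prop.decay}. \qed

\subsection{Consequences}

We set $G=\min(1,m-1)\,G_0$ for $m\geq1$, and $G=0$ otherwise. This function is invariant under $P$ and does not depend on $\zeta$. Let $\|\cdot\|_\Sigma$ be the $L^2$ norm in the variables $(\sigma,y^\perp,y_3,\dots,y_N)$. We fix $\delta>0$, with $\kappa+3\delta<c$ in case (P), and let
\[
\|u\|_\pm=\|e^{\pm\delta|\zeta|}u\|_{L^2(\R^{3N})}\,,\qquad\cN=R^{\frac{7\nu}4-\frac12}\,.
\]

\begin{lemma}\label{lem.G}
We have $4v\|G\|_\Sigma^2=\mathsf C\,\cN^2(1+\cO(R^{-1}))$ and
\[
\|\rho^{-1}G\|_\Sigma+\|m^{-1}\langle y^\perp\rangle G\|_\Sigma+\|\nabla G\|_\Sigma=\cO(R^{-\frac12}\cN)\,.
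\]
\end{lemma}

\begin{proof}
The measure $e^{-\kappa|y^\perp|^2/(2\tau)}\mathrm dy^\perp$ has mass $(2\pi\tau/\kappa)^2$. After normalization, $y_1^\perp+y_2^\perp$ is a planar Gaussian vector with covariance $(2\tau/\kappa)\mathrm{Id}$, so $\rho^\nu$ has mean $(4\tau/\kappa)^{\nu/2}\Gamma(1+\frac\nu2)$. The integral of $G_0^2$ at fixed $\sigma$ is thus
\[
A^4\Big(\frac{2\pi}\kappa\Big)^2\Big(\frac{4\tau}\kappa\Big)^{\frac\nu2}\Gamma\Big(1+\frac\nu2\Big)R^{2\nu-2}m^\nu e^{-\frac{2\nu m}R}\,.
\]
Each $m\in(0,R/2)$ corresponds to two values of $\sigma$. Setting $m=qR/2$, so that $4\tau=Rq(2-q)$, we get $4v\|G_0\|_\Sigma^2=\mathsf C\cN^2$. The region $m\leq2$ contributes $\cO(R^{2\nu-2})$.

The three functions in the second claim are bounded by $C\one_{m\geq1}G_0\big(\rho^{-1}+m^{-1/2}\langle y^\perp/\sqrt m\rangle^2\big)$. Since $\rho^{\nu-2}$ is locally integrable in the plane, their squared norms are at most $CR^{2\nu-2}\int_1^Rm^{\frac{3\nu}2-1}\dd m\leq C\cN^2/R$.
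\end{proof}

\begin{corollary}\label{cor.L2}
We have $\|g-G\|_-=\tO(R^{-\frac12}\cN)$.
\end{corollary}

\begin{proof}
Outside $\cT$, both $g$ and $G$ contribute $\cO(R^{-\infty})$. For $g$, this follows from Proposition \ref{prop.wkb}(i). For $G$, we use that $\fd_j\leq|\zeta|+|y_j^\perp|^2/(2\tau)$ when $m>0$.

On $\cT\cap\{\rho\geq\Lambda^4\}$, we have $|g-G|\leq C\Lambda^2G/\rho$, and Lemma \ref{lem.G} applies. On $\cT\cap\{\rho<\Lambda^4\}$, we have $G\leq\Lambda^4G/\rho$, so it only remains to bound $g$. By \eqref{eq.tube}, the section of this set at fixed $\sigma$ has volume $\tO(\langle m\rangle)$. By Proposition \ref{prop.wkb}(ii), the integral of $g^2$ over the set is
\[
\tO(R^{3\nu-2})\int_{-\Lambda}^R\langle m\rangle^{-1}\dd m=\tO(R^{3\nu-2})=\cO(\cN^2/R)\,.\qedhere
\]
\end{proof}

\section{The interaction term}\label{sec.inter}

Let $\Theta:\R\to[0,1]$ be smooth, with $\Theta=0$ on $(-\infty,-1]$ and $\Theta(t)+\Theta(-t)=1$. For the neighbours $1$ and $2$, we set $\theta=\Theta(-\zeta)$, so that $P\theta P=1-\theta$, and
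\[
I_{12}=\langle[H_R,\theta]\psi,P\psi\rangle\,.
\]
We define $I_{jl}$ in the same way for every pair $j\sim l$. Theorem \ref{thm.main} follows from Proposition \ref{prop.gap} and the next two propositions, because $R^{3\nu-2}e^{-2\kappa R}=\cO(R^{-1}\Delta(R))$.

\begin{proposition}\label{prop.matrix}
There is $E(R)=NE_0+\cO(R^{-2})$ such that, for $1\leq n\leq2^N$,
\[
\lambda_n(H_R)=E(R)+\lambda_n\Big(\sum_{j<l,\ j\sim l}2I_{jl}\,\mathbf S_j\cdot\mathbf S_l\Big)+\tO(R^{3\nu-2}e^{-2\kappa R})\,.
\]
\end{proposition}

\begin{proposition}\label{prop.I}
For $j\sim l$, we have $2I_{jl}=\Delta(R)\big(1+\tO(R^{-\frac12})\big)$.
\end{proposition}

\subsection{The interaction formula}

For a permutation $\pi$, let $U_\pi$ denote its action on the positions or on the spins. From \eqref{eq.agmon}, \eqref{eq.F}, the triangle inequality and the integrability of $k$, we get
\begin{equation}\label{eq.overlap}
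0\leq\langle(1+K)\psi,U_\pi\psi\rangle\leq R^C\exp\Big(-\kappa\sum_j|X_j-X_{\pi(j)}|\Big)\,.
\end{equation}

\subsubsection{The effect of the sealing}

\begin{lemma}\label{lem.seal}
Both $\|K\psi\|^2$ and $\langle K\psi,P\psi\rangle-I_{12}$ are $\tO(R^{3\nu-2}e^{-2\kappa R})$.
\end{lemma}

\begin{proof}
Recall that $k\in L^2(\R^3)$. If $j$ and $l$ are not neighbours, \eqref{eq.agmon} shows that $\|k(x_j-X_l)\psi\|=\cO(R^{-\infty}e^{-\kappa R})$. Up to relabelling, it remains to consider $k(x_1-X_2)$, which is supported in $\mathcal S=\{|y_1-R\omega|\leq L\}$.

On $\mathcal S\setminus\cT$, we have $\sum_{j\geq2}|y_j|\geq\Lambda/4$, and \eqref{eq.agmon} gives again a norm $\cO(R^{-\infty}e^{-\kappa R})$. On $\mathcal S\cap\cT$, we have $|y_j|\leq C\Lambda$ for $j\geq2$ and $\rho\leq C\Lambda$. Proposition \ref{prop.wkb}(ii) then yields
\begin{equation}\label{eq.core}
g+Pg=\tO(R^{\frac{3\nu}2-1})\quad\text{on }\mathcal S\cap\cT\,.
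\end{equation}
Since $\Phi\geq-\kappa L$ on $\mathcal S$, we have $\psi\leq Ce^{-\kappa R}g$ there. This proves the first estimate.

For the second one, we use $H_R\psi=(\mu-K)\psi$, $PH_R=H_RP$ and $P\theta P=1-\theta$ to write
\[
I_{12}=\langle\theta K\psi,P\psi\rangle-\langle\theta\psi,PK\psi\rangle=\langle K\psi,P\psi\rangle-2e^{-2\kappa R}\int(1-\theta)K\,g\,Pg\,.
\]
On $\mathcal S\cap\operatorname{supp}(1-\theta)$, we have $s_2\leq L+1$. Thus $|y_2|\leq\fd+L+1$ and $|\zeta|\leq\fd+2L+1$. A point of this set therefore lies in $\cT$, where \eqref{eq.core} applies, or satisfies $\fd\geq\Lambda/3$, where Proposition \ref{prop.wkb}(i) applies. So $k(x_1-X_2)$ contributes $\tO(R^{3\nu-2})$ to the last integral, and so does $k(x_2-X_1)$. On the supports of all the other terms of $K$, we have $\fd\geq R-2L$, and their contribution is $\cO(R^{-\infty})$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop.matrix}}

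We follow the interaction matrix method of \cite{Her,HS}. Define $\cI:(\mathbb C^2)^{\otimes N}\to\mathcal H$ by
\[
\cI s=(N!)^{-\frac12}\sum_\pi\operatorname{sgn}(\pi)\,U_\pi\psi\otimes U_\pi s\,.
\]
As operators on the spins,
\[
\cI^*\cI=\sum_\pi\operatorname{sgn}(\pi)\langle\psi,U_\pi\psi\rangle U_\pi\,,\qquad\cI^*(H_R-\mu)\cI=-\sum_\pi\operatorname{sgn}(\pi)\langle K\psi,U_\pi\psi\rangle U_\pi\,.
\]
By \eqref{eq.overlap}, $\cI^*\cI=1+\cO(R^Ce^{-2\kappa R})$. Moreover, every $\pi$ other than the identity and the transpositions of neighbours contributes $\cO(R^{-\infty}e^{-2\kappa R})$ to the second sum. The transposition of $j$ and $l$ acts on the spins as $2\mathbf S_j\cdot\mathbf S_l+\frac12$. Lemma \ref{lem.seal} thus gives
\begin{equation}\label{eq.matrix}
\cI^*(H_R-\mu)\cI=E(R)-\mu+\sum_{j<l,\ j\sim l}2I_{jl}\,\mathbf S_j\cdot\mathbf S_l+\tO(R^{3\nu-2}e^{-2\kappa R})\,,
\end{equation}
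where $E(R)=\mu-\langle K\psi,\psi\rangle+\frac12\sum_{j<l,\,j\sim l}I_{jl}=NE_0+\cO(R^{-2})$.

Set $\varepsilon=\|K\psi\|$, so that $\|(H_R-\mu)\cI\|\leq C\varepsilon$. Let $Q$ be the spectral projection of $H_R$ on $(-\infty,NE_0+\eta_1)$ in $\mathcal H$. The spectral theorem gives $\|(1-Q)\cI\|\leq C\varepsilon$, and then $\|\cI^*(H_R-\mu)(1-Q)\cI\|\leq C\varepsilon^2$. By Proposition \ref{prop.gap}, $Q$ has rank at most $2^N$. Hence $Q\cI$ is a bijection onto the range of $Q$, with Gram matrix $1+\cO(R^Ce^{-2\kappa R})$. After orthonormalization, the matrix of $H_R-\mu$ on this range is \eqref{eq.matrix} up to $\cO(\varepsilon^2+\varepsilon R^Ce^{-2\kappa R})$. Lemma \ref{lem.seal} and the min-max principle end the proof. \qed

\subsection{Estimate of the interaction}

We introduce the conjugated commutator $\sC=e^\Phi[H_R,\theta]e^{-\Phi}$. Since $\Phi$ is odd under $P$,
\begin{equation}\label{eq.IC}
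I_{12}=e^{-2\kappa R}\langle\sC g,Pg\rangle\,,\qquad\sC^*=P\sC P\,.
\end{equation}
The next lemma is our version of the computation in \cite[Section 5.2]{DR}. On the WKB state, $\sC$ acts as a function of $\zeta$ whose integral does not depend on $\Theta$.

\begin{lemma}\label{lem.comm}
We have $\|\sC g\|_+\leq C\|g\|_-$. Moreover, there is a function $c_0(\zeta)=\cO(e^{-2\delta|\zeta|})$, independent of $R$, such that
\[
\int_\R c_0(\zeta)\dd\zeta=2v\,,\qquad\|\sC G-c_0G\|_+=\cO(R^{-\frac12}\cN)\,.
\]
\end{lemma}

\begin{proof}
For $j=1,2$, the function $\Phi$ is $\kappa$-Lipschitz in $y_j$. Using $|\hat x-\omega|\leq2|x-s\omega|/s$ for $s>0$, we see that, at a point $y$ where $m>0$,
\begin{equation}\label{eq.dPhi}
|\nabla_{y_j}\Phi(y+z_j)-\kappa\omega|\leq Cm^{-1}\big(|y^\perp|+|\zeta|+|z|\big)\,.
\end{equation}
Here $y+z_j$ is obtained from $y$ by adding $z\in\R^3$ to $y_j$.

\emph{Case} (S). The operator $[H_R,\theta]=-\Theta'(-\zeta)(\partial_{s_1}+\partial_{s_2})-\Theta''(-\zeta)$ is supported in $|\zeta|\leq1$. We test the equation $H^{\mathrm s}_R\psi=\mu\psi$ against $\psi$ times a squared cutoff and use Hardy's inequality. This gives $\|\nabla\psi\|_{L^2(B(y,1))}\leq C\|\psi\|_{L^2(B(y,2))}$, uniformly in $y$ and $R$. As $\Phi$ is Lipschitz, the first claim follows by summing over balls. The second one holds with $c_0=2\kappa\Theta'(-\zeta)-\Theta''(-\zeta)$, by \eqref{eq.dPhi} and Lemma \ref{lem.G}.

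\emph{Case} (P). We have
\[
[H_R,\theta]u(y)=\sum_{j=1}^2\mathrm{p.v.}\int\big(\theta(y)-\theta(y+z_j)\big)u(y+z_j)J(z)\dd z\,,
\]
and the integrand vanishes unless $|\zeta|\leq1+|z|$. By Taylor's formula, the $j$-th term is $\Theta'(-\zeta)$ times the bounded Fourier multiplier $-i\omega\cdot\nabla a(D_{y_j})$, plus an operator with kernel $\cO(|z|^2J(z))$. So $[H_R,\theta]$ is bounded on $L^2$. Conjugation by $e^{\Phi-\delta|\zeta|}$ changes its kernel by $\cO(|z|^2e^{(\kappa+\delta)|z|}J(z))$, which is integrable. Hence $\one_{|\zeta|\leq2}\,e^{\delta|\zeta|}\sC e^{\delta|\zeta|}$ is uniformly bounded. For $|\zeta|>2$, the kernel of $e^{\delta|\zeta|}\sC e^{\delta|\zeta|}$ is $\cO(\one_{|z|\geq1}e^{(\kappa+3\delta)|z|}J(z))$, and Schur's test gives the first claim.

For the second one, we let
\[
c_0(\zeta)=2\int\Big[\big(\Theta(-\zeta)-\Theta(-\zeta+\omega\cdot z)\big)e^{-\kappa\omega\cdot z}+\Theta'(-\zeta)\,\omega\cdot z\Big]J(z)\dd z\,.
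\]
This function has the stated decay, and Fubini's theorem together with \eqref{eq.v} gives $\int c_0=2v$. By \eqref{eq.dPhi}, $|\sC G-c_0G|(y)$ is at most
\[
C\sum_{j=1}^2\int\one_{|\zeta|\leq1+|z|}\,|z|e^{\kappa|z|}\left(|G(y+z_j)-G(y)|+|z|\langle z\rangle\frac{\langle y^\perp\rangle}mG(y)\right)J(z)\dd z\,.
\]
Since $\|G(\cdot+z_j)-G\|_\Sigma\leq C|z|\|\nabla G\|_\Sigma$, we conclude by Minkowski's inequality and Lemma \ref{lem.G}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.I}]
By \eqref{eq.IC}, the form $(u,u')\mapsto\langle\sC u,Pu'\rangle$ is symmetric on real functions. Since $PG=G$, we deduce that
\[
|\langle\sC g,Pg\rangle-\langle\sC G,G\rangle|=|\langle\sC(g+G),P(g-G)\rangle|\leq\|\sC(g+G)\|_+\|g-G\|_-\,.
\]
By Lemmas \ref{lem.G} and \ref{lem.comm} and Corollary \ref{cor.L2}, the right-hand side is $\tO(R^{-1/2}\cN^2)$. As $G$ does not depend on $\zeta$, the same lemmas give
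\[
\langle\sC G,G\rangle=2v\|G\|_\Sigma^2+\cO(R^{-\frac12}\cN^2)=\tfrac12\mathsf C\,\cN^2\big(1+\cO(R^{-\frac12})\big)\,.
\]
It remains to use \eqref{eq.IC} and $\Delta(R)=\mathsf C\,\cN^2e^{-2\kappa R}$.
\end{proof}

\appendix

\section{Decay of the atomic ground state}\label{sec.A}

We prove Proposition \ref{prop.decay}. The function $\varphi$ is positive and locally Lipschitz. In case (S), this regularity is Kato's classical result for Coulomb singularities. In case (P), $\varphi$ belongs to all Sobolev spaces. So only the expansion at infinity has to be established.

In case (S), for $r\geq r_0$, the function $r\varphi(r)$ is a multiple of the Whittaker function $W_{\nu,1/2}(2\kappa r)$, whose asymptotics gives the result.

Consider case (P). The family $a(D+\xi)-V$ is holomorphic for $|\mathrm{Im}\,\xi|<c$, so the Combes-Thomas argument \cite{CT} shows that $e^{\epsilon|x|}\varphi\in L^2$ for some $\epsilon\in(0,\kappa)$. Therefore
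\[
\mathcal L(z)=\int_0^\infty e^{zr}\varphi(r)\dd r
\]
is holomorphic for $\mathrm{Re}\,z<\epsilon$. The odd function $u(r)=r\varphi(|r|)$ solves the one-dimensional equation $(a(D)-E_0)u=Vu$. With $p(z)=a(iz)-E_0$, we get, for $|\mathrm{Re}\,z|<\epsilon$,
\begin{equation}\label{eq.laplace}
p(z)\big(\mathcal L'(z)-\mathcal L'(-z)\big)=\int_\R e^{zr}V(|r|)u(r)\dd r=\mathcal L(z)-\mathcal L(-z)+\mathcal E(z)\,.
\end{equation}
Here $\mathcal E$ is entire and $|\mathcal E(z)|\leq Ce^{r_0|\mathrm{Re}\,z|}$.

We read \eqref{eq.laplace} as a linear differential equation for $\mathcal L(z)$ in the right half-plane, where $\mathcal L(-z)$ is already known. The function $p$ is holomorphic in $\{\mathrm{Re}\,z>-\epsilon\}\setminus[c,+\infty)$. Its only zero there is $\kappa$, and $p'(\kappa)=-v$. Hence $\mathcal L$ extends to $\mathbb C\setminus[\kappa,+\infty)$, and $\kappa$ is a regular singular point with exponent $-\nu<0$. Near $\kappa$,
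\[
\mathcal L(z)=A\,\Gamma(\nu)(\kappa-z)^{-\nu}\mathcal L_1(z)+\mathcal L_2(z)\,,
\]
where $A$ is a constant, $\mathcal L_1$ and $\mathcal L_2$ are holomorphic, and $\mathcal L_1(\kappa)=1$.

On $\{\mathrm{Re}\,z\geq0,\ |\mathrm{Im}\,z|\geq1\}$, the functions $1/p(z)$, $\mathcal L(-z)$ and $\mathcal L'(-z)$ are bounded and tend to $0$ uniformly as $|\mathrm{Im}\,z|\to\infty$. Gr\"onwall's lemma along horizontal lines shows that $e^{-C\mathrm{Re}\,z}\mathcal L(z)$ has the same two properties, for some $C$. For $r>C$, we may thus deform the contour in the inversion formula
\[
\varphi(r)=\frac1{2i\pi}\int_{i\R}e^{-zr}\mathcal L(z)\dd z\,.
\]
For a small $\epsilon'>0$, the new contour consists of a loop around $[\kappa,\kappa+\epsilon']$, two vertical segments on $\mathrm{Re}\,z=\kappa+\epsilon'$, and the half-lines $\{\mathrm{Im}\,z=\pm1,\ \mathrm{Re}\,z\geq\kappa+\epsilon'\}$. We can then differentiate under the integral sign, and Hankel's formula for $1/\Gamma(\nu)$ gives
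\[
\varphi^{(n)}(r)=(-\kappa)^nA\,r^{\nu-1}e^{-\kappa r}\big(1+\cO(r^{-1})\big)+\cO(e^{-(\kappa+\epsilon')r})\,.
\]
If $A$ were zero, the integrals in \eqref{eq.laplace} would converge near $z=\kappa$. Since $p(\kappa)=0$, we would get $\int_0^\infty\sinh(\kappa r)\,rV(r)\varphi(r)\dd r=0$, which is impossible. Thus $A\neq0$, and $A>0$ because $\varphi>0$. \qed

\end{document}
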